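\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[Boundedness of canonically polarized foliations]{Boundedness of canonically polarized foliations in every dimension and rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{claim}{Claim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\cA{{\mathcal A}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cW{{\mathcal W}}
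\newcommand\cX{{\mathcal X}}
\newcommand\cY{{\mathcal Y}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\sF{{\mathscr F}}
\newcommand\KK{{\mathbf K}}
\newcommand\DD{{\mathbf D}}
\newcommand\EE{{\mathbf E}}
\newcommand\wh[1]{\widehat{#1}}
\newcommand\ol[1]{\overline{#1}}
\DeclareMathOperator{\Mob}{Mob}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\begin{abstract}
We prove that foliations $\sF$ with canonical singularities and ample canonical divisor on $n$-dimensional varieties $X$ of klt type form a bounded family once $K_\sF^n$ is fixed and $K_\sF^{n-1}\cdot K_X$ is bounded from above. Nothing is assumed about the rank, the leaves, or the Cartier index. As applications, we obtain boundedness for a fixed Hilbert function in every dimension, uniform bounds for the singularities, and a descending chain condition for volumes.
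\end{abstract}

\maketitle

\section{Introduction}
A moduli theory for foliations of general type requires numerical conditions that bound their canonical models. On surfaces these models were constructed by McQuillan and Brunella (see \cite{McQ08} and \cite{Bru15}). Hacon and Langer \cite{HL21} proved that they are birationally bounded when the Hilbert function $\chi(mK_\sF)$ is fixed. Under the same hypothesis, Chen \cite[Theorem 3.4]{Che21} proved that their minimal partial du Val resolutions are bounded. Passantino \cite{Pas24} replaced the Hilbert function by three numbers: $K_\sF^2$, $K_\sF\cdot K_X$, and the index of $K_\sF$. Boundedness for the adjoint divisors $K_\sF+\epsilon K_X$ on surfaces is proved in \cite{SS23} and \cite{CZ26}. In higher dimension there are results for algebraically integrable foliations \cite{HJLL,Fan25,CLSS26} and for rank one foliations on special varieties \cite{ST26}.

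Here we extend Chen's theorem to every dimension and rank, and we weaken its numerical hypothesis. We call $(X,\sF)$ \emph{canonically polarized} if $X$ is a projective variety of klt type, $\sF$ has canonical singularities, and $K_\sF$ is an ample $\bQ$-Cartier divisor. (See Theorem~\ref{key}.)

\begin{thm}\label{main}
Fix an integer $n\geq2$ and real numbers $v,w>0$. Let $\cS_{n,v,w}$ be the set of canonically polarized $(X,\sF)$ of dimension $n$, of any rank, with
\[K_\sF^n=v\qquad\text{and}\qquad K_\sF^{n-1}\cdot K_X\leq w.\]
There is an integer $m=m(n,v,w)>0$ such that $mK_\sF$ is Cartier and very ample for all $(X,\sF)\in\cS_{n,v,w}$. Moreover, $\cS_{n,v,w}$ is bounded.
\end{thm}

These two numbers are the ones in the theorem of Koll\'ar and Matsusaka \cite{KM83} on ample Cartier divisors. In our setting the Cartier index is not known beforehand, and bounding it is the main difficulty. The bound $w$ cannot be dropped, and $K_\sF^n=v$ cannot be replaced by upper and lower bounds (Remark~\ref{sharp}).

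The first application is the direct analogue of Chen's theorem, with his bounds on the singularities. (See Corollary~\ref{hilb}.)

\begin{cor}
Fix $n$ and a function $P:\bZ_{\geq0}\to\bZ$. The canonically polarized $(X,\sF)$ of dimension $n$ with $\chi(mK_\sF)=P(m)$ for all $m\geq0$ form a bounded family. In particular, the index of $K_\sF$ and the embedding dimension of $X$ are bounded at every point.
\end{cor}

The second concerns the higher-dimensional form of a question of Hacon and Langer on volumes. It needs only that $K_\sF$ is nef and big. (See Theorem~\ref{dcc}.)

\begin{thm}
Fix $n$ and $\lambda>0$. Consider foliations $\sF$ with canonical singularities on projective klt $n$-folds $X$ such that $K_\sF$ is nef and big and $K_\sF^{n-1}\cdot K_X\leq\lambda K_\sF^n$. Their volumes $K_\sF^n$ satisfy the descending chain condition.
\end{thm}

Chen's theorem also allows cusps, at which $K_\sF$ is not $\bQ$-Cartier. Remark~\ref{cusps} explains how our argument covers these surfaces. We do not treat analogues of cusps in higher dimension.

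As in the work of Hacon, McKernan and Xu \cite{HMX13}, we first construct a birationally bounded family and then compare its special and generic fibers. For the first part we apply Birkar's effective birationality theorem \cite{Bir23} to the total space of $K_\sF$. For the second part we use Wronskians along the leaves in place of invariance of plurigenera, and we show that a special fiber with the same volume as the generic fiber deforms. No resolution theorem or minimal model program for foliations is used in the proof of Theorem~\ref{main}.

\section{Preliminaries}
The ground field is $\bC$, except when we pass to generic fibers. We use the minimal model program of \cite{BCHM} and adjunction as in \cite{Kol13}. Log discrepancies are denoted by $A_{X,B}$, or by $A_X$ if $B=0$. A normal variety $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for some $\Delta$.

\subsection{Divisors and volumes}
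Let $X$ be a projective variety of dimension $n\geq2$. A b-divisor $P$ has a coefficient $P(\Phi)\in\bQ$ at each prime divisor $\Phi$ over $X$, and inequalities between b-divisors are coefficientwise. We identify a $\bQ$-Cartier divisor on a model of $X$ with the b-divisor formed by its pullbacks, and we say that this b-divisor \emph{descends} to that model. For two such divisors, $P\preceq Q$ means that $Q-P$ is $\bQ$-linearly equivalent to an effective divisor. By the negativity lemma, if $P$ is nef and its trace on a model is at most a $\bQ$-Cartier divisor $Q$ on that model, then $P\leq Q$.

For a nonzero finite-dimensional subspace $V\subset\bC(X)$, put
\[\Mob(V)(\Phi)=\max\{-\ord_\Phi s : 0\neq s\in V\}.\]
This is a base point free divisor on some model. We call $V$ \emph{birational} if the ratios of its elements generate $\bC(X)$.

\begin{lem}\label{volumes}
Let $M$, $P$, $Q$, $P_i$ be nef and big, and let $D$ be $\bQ$-Cartier, all on models of $X$.
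\begin{enumerate}
\item If $D$ is big, then $P^{n-1}\cdot D\geq(P^n)^{(n-1)/n}\vol(D)^{1/n}$.
\item $\vol(P-Q)\geq P^n-nP^{n-1}\cdot Q$.
\item $\vol(M+tD)=M^n+ntM^{n-1}\cdot D+o(t)$.
\item If $\liminf P_i^n\geq M^n\geq\limsup P_i^{n-1}\cdot M$, then for every rational $\epsilon>0$ we have $P_i\succeq(1-\epsilon)M$ for $i\gg0$.
\item If $P\leq Q$ and $P^n=Q^n$, then $P=Q$.
\end{enumerate}
\end{lem}
Statements (1) and (2) are the inequalities of Khovanskii--Teissier and Siu. Statement (3) is \cite[Theorem A]{BFJ09}, (4) follows from Diskant's inequality \cite[Theorem F]{BFJ09}, and (5) follows from \cite[Theorem A]{FKL16}.

We also use two facts on Okounkov bodies from \cite{KK12}. First, if $V$ is birational, the Okounkov body of $\bigoplus_kV^k$ for a flag valuation has volume $\Mob(V)^n/n!$. Second, let a semigroup generate the group $\bZ^N$ and span the closed convex cone $\Sigma$. Then it contains all but finitely many lattice points of any closed strictly convex cone in $\operatorname{int}\Sigma\cup\{0\}$.

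\subsection{Foliations on normal varieties}
A \emph{foliation} $\sF$ of rank $r\geq1$ is a saturated subsheaf $T_\sF\subset T_X$ of rank $r$ closed under the Lie bracket. It induces a foliation $\sF_Y$ on every model $Y$. Fix a nonzero rational $n$-form $\theta$ and a nonzero rational section $\theta_\sF$ of $\det T_\sF^*$. Their divisors on all models form b-divisors $\KK$ and $\KK_\sF$, with traces $K_Y$ and $K_{\sF_Y}$. If $K_\sF$ is $\bQ$-Cartier, then $\sF$ has \emph{canonical singularities} exactly when $\KK_\sF\geq K_\sF$. For integers $a,b\geq0$ put
\[R_{a,b}=\{s\in\bC(X):\dv s+a\KK+b\KK_\sF\geq0\}.\]
We regard $s$ as the section $s\theta^a\theta_\sF^b$ and call $(a,b)$ its \emph{weight}. The ring $R=\bigoplus R_{a,b}$ is a birational invariant.

\begin{defn}
We call $(X,\sF)$ \emph{minimal} if $X$ is projective, $\bQ$-factorial and klt, $\sF$ has canonical singularities, and $M:=K_\sF$ is nef and big.
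\end{defn}

A small $\bQ$-factorialization of a canonically polarized $(X,\sF)$ is minimal. In that case the b-divisor $K_X$ and the function $A_X$ refer to a fixed such model. Thus $\KK=K_X+A_X-1$ in all cases.

\begin{defn}
A set of foliated varieties is \emph{bounded} if there are a projective morphism $\cX\to T$ of schemes of finite type and a foliation $\cF$ tangent to its fibers such that every member of the set is isomorphic to a fiber $(\cX_t,\cF_t)$.
\end{defn}

\subsection{Restriction to a divisor}
Let $W$ be smooth and projective over an affine variety, and let $Y\subset W$ be a smooth projective prime divisor. Represent $K_W$ by a form with a simple pole along $Y$, and $K_Y$ by its residue. Let $\Pi$ be a relatively nef and big $\bQ$-divisor not containing $Y$, such that $Y+\Pi$ has simple normal crossing support. By Kawamata--Viehweg vanishing,
\begin{equation}\label{KV}
H^0(W,K_W+Y+\lceil\Pi\rceil)\longrightarrow H^0(Y,K_Y+\lceil\Pi|_Y\rceil)\quad\text{is surjective.}
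\end{equation}

\begin{lem}\label{mmp}
Let $B\geq Y$ be a reduced simple normal crossing divisor on $W$. Let $\Xi$ be a semiample $\bQ$-divisor not containing $Y$ such that $K_Y+\Xi|_Y$ is big, and let $\Delta\sim_\bQ\Xi$ be general. Let $W\dashrightarrow W'$ be a sequence of steps of a $(K_W+B+\Delta)$-MMP, and let $\Xi'$ and $L$ be the pushforwards of $\Xi$ and $K_W+B+\Xi$. Then $Y$ is not contracted, its image $Z$ is normal, and
\[L|_Z=K_Z+\Diff+\Xi'|_Z,\qquad \Xi'|_Z\geq\Xi|_Y.\]
Here $\Diff\geq0$ has coefficient one where $Z$ meets another component of the image of $B$. In particular, every section of $l(K_Y+\Xi|_Y)$ is a section of $lL|_Z$.
\end{lem}
\begin{proof}
As long as $Y$ is not contracted, the assertions follow from dlt adjunction and the negativity lemma. They show that $L|_Z$ is big. So $Z$ is not covered by $L$-negative curves, and the next step does not contract it.
\end{proof}

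\subsection{Three theorems on pairs}
\begin{thm}[{\cite[Corollary 1.2]{Bir23}}]\label{birkar}
For each $d$ there are positive integers $a,b$ with the following property. If $W$ is a projective variety of dimension at most $d$ with canonical singularities and $S$ is a nef and big $\bQ$-Cartier Weil divisor on $W$, then $|aK_W+bS|$ defines a birational map.
\end{thm}

\begin{thm}[{\cite[Theorem 1.5]{GKKP}}]\label{gkkp}
Let $(X,E)$ be log canonical with $E$ reduced. A logarithmic form on the log smooth locus of $(X,E)$ has at most logarithmic poles on a log resolution.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{CP19}}]\label{cp}
Let $(F,\Delta)$ be a projective log canonical pair with $K_F+\Delta$ pseudo-effective, and let $H$ be ample on $F$. On an adapted cover, every quotient of the orbifold cotangent sheaf of $(F,\Delta)$ has non-negative degree with respect to $H$.
\end{thm}
The reference treats log smooth pairs and movable classes. The statement above follows by taking a log resolution and giving the exceptional divisors coefficient one.

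\section{Wronskians along the leaves}
Generalized Wronskians are classical. See \cite{Ete21} for an earlier use in foliation theory. We need a version twisted by Bott's flat connection on the normal bundle.

Let $j\geq1$, $k=\binom{j+r}{r}$ and $\beta=kj/(r+1)$. Let $s_1,\dots,s_k$ have weights $(a_i,b_i)$, with all the sums $a_i+b_i$ equal. Near a regular point of $\sF$, choose coordinates in which $\sF$ is spanned by $\partial_1,\dots,\partial_r$, and write
\begin{equation}\label{local}
s_i\theta^{a_i}\theta_\sF^{b_i}=\hat s_i\,(dy_1\cdots dy_n)^{a_i}(dy_1\cdots dy_r)^{b_i}.
\end{equation}
A change of such coordinates multiplies $\hat s_i$ by a unit independent of $i$ and by a unit which is constant on the leaves. Therefore $\det(\partial^\alpha\hat s_i)$, where $\alpha\in\bZ_{\geq0}^r$ and $|\alpha|\leq j$, is the local expression of a section of weight $\sum_i(a_i,b_i)+(0,\beta)$. This is the \emph{Wronskian along $\sF$}. It is rational, since leafwise jets and Bott's connection are algebraic. For sections of equal weight there is also the Wronskian along $T_X$. It has $n$ in place of $r$ and adds $(\beta,0)$ to the weight.

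A foliation is regular in codimension one on every smooth model, so $R$ is closed under both kinds of Wronskians.

For rational functions $f_0,\dots,f_r$ put
\[\Jac(f)=f_0^{r+1}\,d(f_1/f_0)\wedge\dots\wedge d(f_r/f_0)|_\sF\big/\theta_\sF.\]
Let $f^\alpha$ run through the monomials of degree $j$ in $f_0,\dots,f_r$, and give all the functions $sf^\alpha$ the same weight. Using $f_i/f_0$ as coordinates on the leaves, we see that their Wronskian is a nonzero constant times
\begin{equation}\label{vandermonde}
s^k\Jac(f)^\beta.
\end{equation}

Let $Y$ be a smooth projective model, embedded by a space of functions $U$. Put $H_Y=\Mob(U)$, and let $J_Y$ be $\Mob$ of the span of all $\Jac(f)$ with $f_i\in U$. Define $\DD_Y=J_Y-(r+1)H_Y$. Then $\DD_Y(\Phi)$ is the maximum of $-\ord_\Phi(\eta|_\sF/\theta_\sF)$ over the $r$-forms $\eta$ that are regular at the center of $\Phi$ on $Y$. In particular $\DD_Y\leq\KK_\sF$. The same construction along $T_X$ gives a divisor $J'_Y$ with $J'_Y-(n+1)H_Y=K_Y$.

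\begin{lem}\label{tower}
Let $Y_N\to\dots\to Y_0$ be smooth projective models such that $\DD_{Y_i}$ descends to $Y_{i+1}$. Then
\[\sum_{i=1}^NK_{\sF_{Y_i}}\leq\sum_{i=0}^{N-1}\DD_{Y_i}+K_{Y_N}-K_{Y_0}.\]
\end{lem}
\begin{proof}
Work at the generic point of a prime divisor of $Y_{i+1}$. By the theory of elementary divisors, the determinant of the pullback map on $1$-forms kills the cokernel of the pullback map on $r$-forms. Hence $K_{\sF_{Y_{i+1}}}\leq\DD_{Y_i}+K_{Y_{i+1}}-K_{Y_i}$ on $Y_{i+1}$. Both sides descend to $Y_{i+1}$, so this is an inequality of b-divisors. Now sum over $i$.
\end{proof}

The next proposition says that Wronskians recover $K_\sF$ asymptotically from any birational linear system.

\begin{prop}\label{generation}
Let $(X,\sF)$ be minimal. Let $\cA\subset R$ be a bigraded subalgebra which is closed under Wronskians and has a birational piece. For every rational $\epsilon>0$ there are $a,b>0$ such that $\cA_{a,b}$ is birational, $t:=a/b<\epsilon$, and $P:=\Mob(\cA_{a,b})/b$ satisfies
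\begin{enumerate}
\item $P\succeq(1-\epsilon)M$;
\item $0\leq M+tK_X-P\leq\epsilon A_X$;
\item $M^{n-1}\cdot(M+tK_X-P)\leq\epsilon t$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a log resolution $Y_0$ of $X$. Take $N$ so large that $\gamma:=\vol(NM+K_{Y_0})^{1/n}>0$, and choose a tower as in Lemma~\ref{tower}. Put
\[H=(r+1)\sum_{i<N}H_{Y_i}+(n+1)H_{Y_N},\qquad J=\sum_{i<N}J_{Y_i}+J'_{Y_N}.\]
Since $\sF$ is canonical, the lemma gives $J-H\geq NM+K_{Y_0}$.

Say that a semiample divisor $P$ is \emph{attained in weight} $u\in\bQ^2$ if, for some $m>0$, the space $\cA_{mu}$ is birational and $mP\preceq\Mob(\cA_{mu})$.

\begin{claim}
Let $Q$ be semiample and $\delta>0$ rational. If $Q+\delta H$ is attained in weight $u$, then $Q+\delta J$ is attained in weights arbitrarily close to $u+\delta(1,N)$.
\end{claim}
We can exchange the summands of $H$ for those of $J$ one at a time. So suppose that $Q+\delta(r+1)H_Y$ is attained by $V=\cA_{mu}$. The ring $\bigoplus_lH^0(l\Mob V)$ is finite and birational over $\bigoplus_lV^l$. Its conductor contains some $0\neq g\in V^{l_0}$. Take $l$ large and divisible, and put $j=lm\delta(r+1)$. There is a rational function $h\neq0$ such that
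\[ghsf^\alpha\in\cA_{(l+l_0)mu}\qquad\text{for all } s\in H^0(lmQ),\ f_0,\dots,f_r\in U,\ |\alpha|=j.\]
By \eqref{vandermonde}, all the functions $(ghs)^k\Jac(f)^\beta$ lie in $\cA$, in weight $k(l+l_0)mu+(0,\beta)$. Multiply them by $V$ to get a birational space, and divide by $klm$. Since $\beta/klm=\delta$, the divisor $Q+\delta J_Y$ is attained in weights tending to $u+(0,\delta)$. The argument along $T_X$ is the same. This proves the claim.

Let $\cA_{u_0}$ be birational and $P_0=\Mob(\cA_{u_0})$. Fix an integer $T>0$ and put $\delta=T/l$ with $l\gg0$. We construct $P_1,\dots,P_l$ with $P_i^n\geq1$, where $P_i$ is attained within distance $i/l$ of $u_0+i\delta(1,N)$. The constants below do not depend on $i$ or $l$.

A divisor attained in weight $(a,b)$ is $\preceq aK_X+bM$. Hence $P_i\preceq CM$ for a constant $C$. By Lemma~\ref{volumes}(2), $P_i-\delta_0H$ is big for a constant $\delta_0>0$. Let $Q$ be the normalized mobile part of a sufficiently divisible multiple of $P_i-\delta H$. By Fujita approximation and Lemma~\ref{volumes}(2),
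\[Q^n\geq P_i^n-n\delta P_i^{n-1}\cdot H-\delta^2.\]
Also $Q\succeq(1-\delta/\delta_0)P_i$, because $P_i$ is semiample and $P_i-\delta_0H$ is big. The claim applies to $P_{i+1}:=Q+\delta J$. By Lemma~\ref{volumes}(1),
\begin{align*}
P_{i+1}^n\geq Q^n+n\delta Q^{n-1}\cdot J&\geq P_i^n+n\delta P_i^{n-1}\cdot(J-H)-O(\delta^2)\\
&\geq P_i^n+n\delta\gamma(P_i^n)^{(n-1)/n}-O(\delta^2).
\end{align*}
So each step increases $(P_i^n)^{1/n}$ by at least $\delta\gamma-O(\delta^2)$, and $(P_l^n)^{1/n}\geq T\gamma$ for $l\gg0$.

Let $T\to\infty$ and then $N\to\infty$. By Lemma~\ref{volumes}(3), we get birational pieces $\cA_{a,b}$ with $0<t=a/b\to0$ such that $P=\Mob(\cA_{a,b})/b$ satisfies
\[P\leq M+tK_X,\qquad P^n\geq M^n+ntM^{n-1}\cdot K_X-o(t).\]
Now Lemma~\ref{volumes}(4) gives (1). Lemma~\ref{volumes}(1), applied to $M^{n-1}\cdot P$, gives (3).

For (2), view $\frac1b|\cA_{a,b}|$ as a $\bQ$-linear system on $Y_0$ in the class of $M+tK_X$. Let $\mu$ be its multiplicity at a closed point $y$, let $E_y$ be the exceptional divisor over $y$, and let $G$ be very ample on $Y_0$. We have $(1-\epsilon')M\preceq P\leq M+tK_X-\mu E_y$ with $\epsilon'\to0$. The divisor $G-E_y$ is nef, and intersecting with $(G-E_y)^{n-1}$ gives
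\[\mu\leq G^{n-1}\cdot(\epsilon'M+tK_X).\]
This tends to zero uniformly in $y$. A $\bQ$-linear system of multiplicity at most $\mu$ everywhere vanishes along any $\Phi$ to order at most $\mu A_{Y_0}(\Phi)$. Since $X$ is klt, $A_{Y_0}$ is at most a constant times $A_X$. This proves (2).
\end{proof}

\section{Birational boundedness}
We begin with two lemmas that compare the singularities of $\sF$ with those of $X$. For results of this kind in the algebraically integrable and surface cases, see \cite{CHL25} and \cite[Section 2]{CZ26}.

\begin{lem}\label{discrep}
Let $(X,E)$ be plt, where $E$ is zero or an invariant prime divisor, and let $K_\sF$ be $\bQ$-Cartier. Then $A_{X,E}\geq\KK_\sF-K_\sF$.
\end{lem}
\begin{proof}
Pass to a local index one cover of $K_X+E-K_\sF$. At a divisor with ramification index $e$, the left side is multiplied by $e$, and the right side is at least $e$ times its old value. So we may assume that $K_X+E-K_\sF$ is Cartier. A local generator is an $(n-r)$-form defining $\sF$ with a simple pole along $E$. The pole is logarithmic because $E$ is invariant. The order of this form along a divisor $\Phi$ over $X$ is $A_{X,E}(\Phi)-1-(\KK_\sF-K_\sF)(\Phi)$. By Theorem~\ref{gkkp} this is at least $-1$.
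\end{proof}

\begin{lem}\label{crepant}
Let $(X,\sF)$ be minimal and let $E$ be an invariant prime divisor. There is a projective birational morphism $f:X'\to X$ such that $(X',f_*^{-1}E)$ is $\bQ$-factorial and plt, and $K_{\sF_{X'}}=f^*K_\sF$.
\end{lem}
\begin{proof}
Take a dlt modification \cite[Theorem 1.34]{Kol13}. Thus $(X',B)$ is $\bQ$-factorial and dlt, $B$ is the sum of $f_*^{-1}E$ and the exceptional divisors, and $K_{X'}+B$ is $f$-nef. Let $B'$ be the non-invariant part of $B$. The divisor $G=K_{\sF_{X'}}+B'-f^*K_\sF$ is effective and exceptional. It suffices to show that $G=0$.

Suppose not. Let $d=\dim f(G)$, and let $H$ and $H_0$ be ample on $X'$ and $X$. By the Hodge index theorem, $G^2\cdot(f^*H_0)^d\cdot H^{n-2-d}<0$. So $G$ has negative $H$-degree on a component $F$ of a general fiber of $\Gamma\to f(\Gamma)$, for some component $\Gamma$ of $G$.

By adjunction, $(K_{X'}+B)|_F=K_F+B_F$ is nef and log canonical. At the codimension one points of $F$, the pair $(X',B)$ is either log smooth or a quotient of a smooth pair by a cyclic group of some order $e$, acting freely in codimension one. In the second case $B_F$ has coefficient $1-1/e$. So $\Omega^1_{X'}(\log B)$ is an orbifold vector bundle at these points. Pull it back to a cover adapted to $(F,B_F)$. By the residue sequence of $\Gamma$ and the conormal sequence of $F\subset\Gamma$, in codimension one it is an iterated extension of trivial bundles and the orbifold cotangent bundle of $(F,B_F)$. By Theorem~\ref{cp}, it has non-negative minimal slope, and hence so has its $r$-th exterior power.

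The natural map $\Omega^r_{X'}(\log B)\to\cO(K_{\sF_{X'}}+B')$ is surjective at the generic point of $\Gamma$, hence at that of $F$. So $(K_{\sF_{X'}}+B')|_F\equiv G|_F$ has non-negative degree, a contradiction.
\end{proof}

\begin{prop}\label{effective}
There is an integer $m_0=m_0(n)$ with the following properties.
\begin{enumerate}
\item If $(X,\sF)$ is minimal, then $R_{a,b}$ is birational for some $1\leq a,b\leq m_0$.
\item Let $(X,\sF)$ be canonically polarized and let $E$ be an invariant prime divisor. For some $1\leq a,b\leq m_0$, the restriction of $|a(K_X+E)+bK_\sF|$ to $E$ defines a birational map.
\end{enumerate}
\end{prop}
\begin{proof}
In case (1) put $E=0$. In case (2), Lemma~\ref{crepant} lets us replace $X$ by a minimal model on which $(X,E)$ is plt, $M$ is semiample and $M|_E$ is big. We take $\theta$ with a simple pole along $E$.

\begin{enumerate}[wide,label=\textbf{Step \arabic*.},itemsep=4pt]
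\item Consider the compactified total space of $K_\sF$,
\[p:W=\operatorname{Proj}_X\bigoplus_{l\geq0}\bigoplus_{k=0}^l\cO_X(kK_\sF)z^{-k}\longrightarrow X.\]
Locally over $X$ it is a cyclic quotient of the product of $\bP^1$ with the index one cover of $K_\sF$, and the action is free in codimension one. So $(W,W_E)$ is plt, where $W_E=p^*E$. The sections $S=\{z=0\}$ and $S_\infty$ are disjoint. Using the form $\theta\wedge dz/z$, we have
\[\dv z=S-S_\infty-p^*M,\qquad K_W+S+S_\infty=p^*K_X.\]
Thus $S$ is a nef and big Weil divisor. In case (2) it is semiample and big on $W_E$.

\emph{Claim.} If a divisor $\Gamma$ over $W$ has center in $S$, then $A_{W,W_E}(\Gamma)\geq1$.

The restriction of $\ord_\Gamma$ to $\bC(X)$ is $e\ord_\Phi$ for a divisor $\Phi$ and an integer $e\geq0$. Logarithmic forms pull back to logarithmic forms, so $A_{W,W_E+S+S_\infty}(\Gamma)\geq eA_{X,E}(\Phi)$. By Lemma~\ref{discrep},
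\[A_{W,W_E}(\Gamma)\geq S(\Gamma)+e(\KK_\sF-M)(\Phi)=\ord_\Gamma z+e\KK_\sF(\Phi).\]
The middle expression is positive and the last is an integer. This proves the claim.

\item Let $G$ be $W$ or, in case (2), $W_E$ with its different. This is a klt pair. By the claim and adjunction, no divisor over $G$ of log discrepancy less than one has center in $S$. Take a $\bQ$-factorial model of $G$ that extracts exactly the exceptional divisors of log discrepancy less than one. It has canonical singularities. The pullback of $S$ to it is the strict transform, so it is an integral divisor. By Theorem~\ref{birkar}, there are $a,b$ depending only on $n$ such that the sections of $aK_{\wh G}+bS$ define a birational map on every resolution $\wh G$ of $G$.

\item In case (2), let $\wh W$ be a log resolution and $Y$ the strict transform of $W_E$. We apply Lemma~\ref{mmp} with $B=Y$ and $\Xi=(b/a)S$. By Step 2, both $K_{\wh W}+Y+\Xi$ and $K_Y+\Xi|_Y$ are big. Since $Y$ is not in the augmented base locus of $\Xi$, an MMP with scaling ends with a nef and big divisor $L\leq K_{\wh W}+Y+\Xi$. The lemma gives $aL|_Y\geq\Lambda$, where $\Lambda$ is $\Mob$ of the birational space of sections of $aK_Y+bS$.

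Blow up further, so that $L$ and $\Lambda$ descend and \eqref{KV} applies. For $k>0$, $h^0(K_Y+k\Lambda)$ is a nonzero polynomial in $k$ of degree $n$. It is nonzero for some $k\leq n+1$, so $|K_Y+(n+2)\Lambda|$ is birational. Lift this system by \eqref{KV} with $\Pi=(n+2)L$, and push it forward to $W$. After replacing $(a,b)$ by $(1+(n+2)a,(n+2)b)$, the restriction of $|a(K_W+W_E)+bS|$ to $W_E$ is birational.

\item In both cases
\[H^0(W,a(K_W+W_E)+bS)=\bigoplus_{k=a}^{b-a}H^0(X,a(K_X+E)+kK_\sF)\,z^{-k}.\]
Let $K$ be $\bC(X)$ in case (1) and $\bC(E)$ in case (2). There are homogeneous sections $\sigma_i=g_iz^{-k_i}$, not vanishing along $W_E$, whose ratios generate $K(z)$. So the differences of the $k_i$ have greatest common divisor one. Hence there are monomials $\mu_1,\mu_2$ in the $\sigma_i$, of the same bounded degree, such that $\mu_2/\mu_1$ has degree one in $z$. The sections $\sigma_i\mu_1^{b-k_i}\mu_2^{k_i}$ all have the same bounded weight. Their ratios, together with $\mu_2/\mu_1$, generate $K(z)$. So their ratios generate $K$. This proves (2).

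For (1) it remains to check that $g_i\in R_{a,k_i}$. Given $\Phi$ over $X$, let $\ord_\Gamma$ be the Gauss extension of $\ord_\Phi$ with $\ord_\Gamma z=-\KK_\sF(\Phi)$. Then $S(\Gamma)=\max\{0,(M-\KK_\sF)(\Phi)\}=0$, and $\theta\wedge dz/z$ has order $\KK(\Phi)$ along $\Gamma$. By Step 2 and $\bC^*$-invariance, the $\sigma_i$ can be chosen regular on every resolution. Regularity along $\Gamma$ says that $\ord_\Phi g_i+a\KK(\Phi)+k_i\KK_\sF(\Phi)\geq0$.\qedhere
\end{enumerate}
\end{proof}

\begin{prop}\label{family}
Let $(X_j,\sF_j)$ be a sequence of minimal or canonically polarized foliated $n$-folds with $K_{\sF_j}^n\to v>0$ and $K_{\sF_j}^{n-1}\cdot K_{X_j}\leq w$. After passing to a subsequence, there exist
\begin{itemize}
\item a smooth projective morphism $\cY\to T$ onto a smooth variety, and a foliation $\cF$ tangent to the fibers and regular in codimension one on each fiber;
\item relative forms $\theta$ and $\theta_\cF$, a weight $u_0$, and a finite set $V_0\subset\bC(\cY)$;
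\item points $t_j\in T$, with only finitely many in any proper closed subset,
\end{itemize}
with the following properties. The fiber $(Y_j,\cF_{t_j})$ is birational to $(X_j,\sF_j)$, and $V_0$ spans a birational subspace of $R_{u_0}$ on it. If $(X_j,\sF_j)$ is canonically polarized, every invariant prime divisor of $X_j$ is a divisor on $Y_j$.
\end{prop}
\begin{proof}
We drop the index $j$. Take a birational $R_{a,b}$ as in Proposition~\ref{effective}(1), and general elements $s_0,\dots,s_{n+1}$ of it. Put $x_i=s_i/s_0$. These functions generate $\bC(X)$, and we may take $\theta=dx_1\cdots dx_n$ and $\theta_\sF=dx_1\cdots dx_r|_\sF$. Consider the Jacobians
\[J=s_0^{n+1}dx_1\cdots dx_n,\qquad J_I=s_0^{r+1}dx_I|_\sF\quad(I\subset\{1,\dots,n\},\ |I|=r).\]
They are regular sections of bounded weight. With $I_0=\{1,\dots,r\}$, the functions $h_I=J_I/J_{I_0}$ are the Pl\"ucker coordinates of $\sF$. The section $s_0$ equals $g\theta^a\theta_\sF^b$, where $g=s_0^{1+a(n+1)+b(r+1)}/(J^aJ_{I_0}^b)$.

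Let $B$ be the sum of the invariant prime divisors of $X$ on which $J$ vanishes. Then $M^{n-1}\cdot B$ is bounded. Let $V$ be the product of the spaces $\langle1,x_1,\dots,x_{n+1}\rangle$ and $\langle1,g,h_I\rangle$ and all the nonzero spaces $H^0(X,a'(K_X+B)+b'K_\sF)$ with $1\leq a',b'\leq m_0$. Then $M^{n-1}\cdot\Mob(V)$ is bounded. So $\Mob(V)^n$ is bounded by Lemma~\ref{volumes}(1). Thus $V$ maps $X$ birationally onto a variety of bounded degree, and hence into a projective space of bounded dimension. The functions $x_i,g,h_I$ are ratios of linear forms there.

In the canonically polarized case no invariant divisor is contracted, because the image dominates the image under each factor of $V$. Indeed, the components of $B$ are handled by Proposition~\ref{effective}(2), and along any other invariant divisor the map $(s_0:\dots:s_n)$ is generically \'etale.

These data are parametrized by a scheme of finite type, by the theory of Chow varieties. Let $T$ be a minimal closed subset containing the parameter points for infinitely many $j$. Resolve the generic fiber and shrink $T$. The $h_I$ define $\cF$, and we take $u_0=(a,b)$ and $V_0=\{g,gx_1,\dots,gx_{n+1}\}$.
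\end{proof}

Fix a countable algebraically closed field $k_0\subset\bC$ over which this family is defined. For a field $k\supset k_0(T)$, let $\cY_k$ be the corresponding generic fiber. Finitely many models, divisors and functions over $k$ are defined over a variety $T'$ of finite type dominating $T$. Since all but finitely many $t_j$ lift to any dense open subset of $T'$, such data can be \emph{specialized} to $Y_j$ for $j\gg0$.

\begin{lem}\label{generic}
We have $V_0\subset R_{u_0}(\cY_k)$, and every nonzero piece satisfies
\[\Mob(R_{a,b}(\cY_k))^n\leq(aw+bv)^n/v^{n-1}.\]
\end{lem}
\begin{proof}
A pole of an element of $V_0$ on a model of $\cY_k$ would specialize to a pole on a model of $Y_j$. This gives the first assertion.

Let $P=\Mob(R_{a,b}(\cY_k))$. Choose a tower $Y'_N\to\dots\to Y'_0=\cY_k$ as in Lemma~\ref{tower}, such that $P$ descends to $Y'_1$. Then $P\leq aK_{Y'_N}+bK_{\cF_{Y'_i}}$ for $1\leq i\leq N$. Choose $C$, independent of $N$, with $-K_{Y'_0}\preceq C\Mob(V_0)$. Averaging over $i$ gives
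\[P\preceq aK_{Y'_N}+\frac bN\Big(\sum_{i<N}\DD_{Y'_i}+K_{Y'_N}+C\Mob(V_0)\Big).\]
Specialize to $Y_j$ and intersect with $M_j^{n-1}$, where $M_j=K_{\sF_j}$. The specializations of $\DD_{Y'_i}$ and $K_{Y'_N}$ are at most $\KK_{\sF_j}$ and $\KK$. Hence $M_j^{n-1}\cdot P_j\leq aw+bM_j^n+C'/N$, with $C'$ independent of $j$ and $N$. Apply Lemma~\ref{volumes}(1), and let $j\to\infty$ and then $N\to\infty$.
\end{proof}

\section{Boundedness of canonically polarized foliations}
\begin{thm}\label{key}
There is an integer $m=m(n,v,w)>0$ such that $mK_\sF$ is Cartier and very ample for every $(X,\sF)\in\cS_{n,v,w}$. The set $\cS_{n,v,w}$ is bounded.
\end{thm}
\begin{proof}
Suppose that there is no such $m$. Choose $(X_j,\sF_j)\in\cS_{n,v,w}$ for which $j!K_{\sF_j}$ is not a very ample Cartier divisor, and apply Proposition~\ref{family}. Fix one member $(X,\sF)$ of the resulting subsequence, and put $M=K_\sF$. For a weight $u=(a,b)$, write $D_u=aK_X+bM$. We will show that $(X,\sF)$ deforms to a model of the generic fiber.

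\begin{enumerate}[wide,label=\textbf{Step \arabic*.},itemsep=6pt]
\item \emph{Reduction to the special fiber.}
Choose a smooth affine curve $C$ and a morphism $C\to T$ which sends a point $0$ to the parameter of $X$, and whose image contains a point that is generic over $k_0$. Then $k_0(T)\subset\bC(C)$. From now on $\cY$ denotes the family over $C$. Let $Y$ be its fiber over $0$, let $\tau$ be a parameter at $0$, and let $\cR=R(\cY_{\bC(C)})$.

For a finite-dimensional $\bC(C)$-subspace $U\subset\bC(\cY)$, let $U^\circ$ be the free $\cO_{C,0}$-module of elements without a pole along $Y$. Let $\ol U\subset\bC(Y)=\bC(X)$ be its \emph{reduction}. A basis of $U^\circ$ defines a relatively base point free divisor $\Mob(U^\circ)$ on a model of $\cY$. It restricts to $\Mob(U)$ on the generic fiber and to $\Mob(\ol U)$ on the component $Y$ of the special fiber. So $\Mob(\ol U)^n\leq\Mob(U)^n$, and Lemma~\ref{generic} gives
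\begin{equation}\label{upper}
\Mob(\ol\cR_{a,b})^n\leq(aw+bv)^n/v^{n-1}.
\end{equation}
Wronskians commute with reduction, because $\cF$ is tangent to $Y$. Hence $\ol\cR$ is closed under Wronskians. Therefore Proposition~\ref{generation} applies to
\[\cA=\ol\cR\cap R(X),\]
which contains the restriction of $V_0$.

We also record a consequence of \eqref{KV}. Let $\Pi$ be a positive rational combination of divisors $\Mob(U^\circ)$ which is big over $C$. Applying \eqref{KV} on a log resolution, with the form $\theta\wedge d\tau/\tau$, gives the following.
\begin{quote}
$(*)$ If $s\in\bC(X)$ satisfies $\dv s+\KK+\Pi|_Y>-1$ at every divisor, then $s$ is the reduction of a function $\tilde s$ with $\dv\tilde s+\KK+\Pi>-1$ at every divisor over the generic fiber.
\end{quote}

\item \emph{Claim.} $\ol\cR_u\subset H^0(X,D_u)$ for every $u=(a,b)$ with $a>0$.

Elements of $\ol\cR_u$ are regular sections on $Y$. So they have no pole along an invariant divisor of $X$, by Proposition~\ref{family}. Let $E\subset X$ be a non-invariant prime divisor. At a general point of $E$, choose algebraic local parameters $y_1,\dots,y_n$ such that $E=\{y_1=0\}$ and $y_1,\dots,y_r$ are coordinates on the leaves. Let $\nu(s)\in\bZ^n$ be the lexicographic valuation of the function $\hat s$ defined by \eqref{local}. Its first entry $\nu_1$ is the order along $E$.

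The points $(\nu(s);a,b)$ with $0\neq s\in\ol\cR_{a,b}$ form a semigroup. It generates $\bZ^{n+2}$, as one sees from $V_0$ and its Jacobians. Let $\Sigma$ be its closed convex cone, and let $\Sigma_t\subset\bR^n$ be the slice $(a,b)=(t,1)$. By \eqref{upper}, for small rational $t>0$,
\begin{equation}\label{slice}
n!\vol(\Sigma_t)\leq v+nwt+O(t^2).
\end{equation}
Let $\Sigma_M$ be the Okounkov body of $M$. The spaces of Proposition~\ref{generation} give convex bodies that lie both in $\Sigma_t$ and in the Okounkov body of $M+tK_X$, with $t\to0$ and with volumes tending to $v/n!$. By continuity of Okounkov bodies \cite{LM09}, $\Sigma_M\subset\Sigma_0$. Since $M$ is ample, $\Sigma_M$ contains a neighborhood of the origin in $\bR^n_{\geq0}$.

Put $\delta=\sup\{-\nu_1(q):q\in\Sigma,\ a(q)=1\}$. We must show that $\delta\leq0$.

First we show that $\delta$ is finite. Fix $q_0\in\Sigma$ with $a(q_0)=1$ and $\nu_1(q_0)\geq0$. Let $q\in\Sigma$ have $a(q)=1$ and $\nu_1(q)=-\rho<0$. For small $t$, the slice $\Sigma_t$ contains both
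\[t\nu(q_0)+(1-tb(q_0))\Sigma_M\qquad\text{and}\qquad t\nu(q)+(1-tb(q))\Sigma_M.\]
The first body lies in $\{\nu_1\geq0\}$. The part of the second in $\{\nu_1<0\}$ has volume at least $\kappa\rho t-o(t)$, where $\kappa>0$ depends only on $\Sigma_M$. Comparing with \eqref{slice} gives $n!\kappa\rho\leq nw+nvb(q_0)$. So $\delta$ is finite.

Suppose that $\delta>0$, and put $p=\lceil\delta\rceil\geq1$. Let $e_1,\dots,e_n$ be the standard basis of $\bR^n\subset\bR^{n+2}$, and let $e'=(pe_1;-1,1)$. We assert that
\begin{equation}\label{closure}
q,\ q+e',\ q+e_2,\dots,q+e_r\in\Sigma\quad\Longrightarrow\quad q+\tfrac1{r+1}\big((p-1)e_1;-1,2\big)\in\Sigma.
\end{equation}
We may assume that these points are rational and interior. For $j$ large and divisible, the points $jq+\alpha_1e'+\alpha_2e_2+\dots+\alpha_re_r$ with $\alpha\in\bZ^r_{\geq0}$ and $|\alpha|\leq j$ come from sections $s_\alpha\in\ol\cR$. They all have the same $a+b$, so their Wronskian is defined.

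For $i\leq r$, the leafwise derivative with respect to $y_i$ has the form $\partial_i+\sum_{l>r}h_{il}\partial_l$ with $h_{il}$ regular. Since $e_i-e_l$ is lexicographically positive, $y_i$ times this derivative acts on leading monomials as $y_i\partial_i$. Passing to a flat frame multiplies each $\hat s_\alpha$ by a unit, which does not change its valuation. The first $r$ coordinates of the points $\nu(s_\alpha)$ form an invertible affine image of the set of $\alpha$, so no nonzero polynomial of degree at most $j$ vanishes on all of them. Hence the leading terms in the determinant do not cancel, and the Wronskian has valuation $\sum_\alpha\nu(s_\alpha)-\beta(e_1+\dots+e_r)$. Since $\sum_\alpha\alpha_i=\beta$, dividing by $kj$ proves \eqref{closure}.

Now take $q\in\Sigma$ with $a(q)=1$ and $\nu_1(q)=-\rho$, where $0<\rho\leq\delta$. Then $q+e'$ has $a=0$ and $\nu_1=p-\rho\geq0$. Add to $q$ a large multiple of $(0,\epsilon,\dots,\epsilon;0,1)$, with $\epsilon>0$ small. This changes neither $a(q)$ nor $\nu_1(q)$. Because $\Sigma_M\subset\Sigma_0$, it makes the hypothesis of \eqref{closure} hold. The conclusion gives
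\[\rho-\frac{p-1}{r+1}\leq\frac r{r+1}\,\delta.\]
Letting $\rho\to\delta$ gives $\delta\leq p-1$, a contradiction. This proves the claim. The same proof applies after any finite base change of $C$.

\item \emph{Claim.} There is a subspace $U_1\subset\cR_{u_1}$, with $u_1=(2,m)$ for some $m$, such that $\ol U_1$ generates $\cO_X(D_{u_1})$ and defines an immersion at every codimension one point of $X$.

The $M$-degrees of the prime divisors of $X$ are bounded below by a positive number. So Proposition~\ref{generation}(3) gives a birational $V'=\cA_{a',b'}$ such that $\EE:=(D_{(a',b')}-\Mob V')/a'$ has coefficients less than one on $X$. Let $\cJ\subset\cO_X(2K_X)$ be the sheaf of functions $s$ with $\dv s+\KK+K_X-\EE>-1$. It is coherent, being a direct image from a log resolution, and it equals $\cO_X(2K_X)$ in codimension one. For $m$ large and divisible, $H^0(\cJ(mM))$ generates and defines an immersion in codimension one. Computing on a log resolution, we find $\eta>0$ such that the elements $s$ of a basis satisfy
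\[\dv s+\KK+K_X+mM-\EE+1\geq\eta A_X.\]

Take $V''=\cA_{a'',b''}$ from Proposition~\ref{generation}, with $m\epsilon<\eta$ and $a''/b''<1/m<a'/b'$. Write $(1,m)=\mu'(a',b')+\mu''(a'',b'')$ with $\mu',\mu''>0$. Let $U',U''$ be subspaces of $\cR$ with reductions $V',V''$, and put $\Pi=\mu'\Mob(U'^\circ)+\mu''\Mob(U''^\circ)$. Then
\[\Pi|_Y\geq K_X+mM-\EE-m\epsilon A_X,\]
so $(*)$ lifts the basis. On the generic fiber $\Pi\leq\KK+m\KK_\cF$, so the lifts lie in $\cR_{2,m}$. Let $U_1$ be their span.

\item \emph{Choice of a boundary.}
Let $U_2\subset\cR_{u_2}$ be spanned by the Jacobians along $\cF$ of elements of $U_1$, so that $u_2=(r+1)u_1+(0,1)$. By Steps 2 and 3, the divisors $\EE_i=D_{u_i}-\Mob(\ol U_i)$, for $i=1,2$, are effective and have trace zero on $X$.

The values of $A_X$ have bounded denominators. Fix $0<\epsilon_0<1$ such that $(1-\epsilon_0)A_X(\Phi)\leq1$ implies $A_X(\Phi)\leq1$. Fix a large integer $c$, depending only on $(X,\sF)$, to be specified in Step 6. Next choose a small rational $\lambda>0$ and put $\lambda_1=\lambda_2=\lambda$. Finally let $U_3\subset\cR_{u_3}$, with $u_3=(a_3,b_3)$, lift a space given by Proposition~\ref{generation} for a very small $\epsilon$. Put $\lambda_3=c/b_3$ and $\EE_3=D_{u_3}-\Mob(\ol U_3)$. Define
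\[\Xi=\sum_{i=1}^3\lambda_i\Mob(U_i^\circ),\qquad(a,b)=\sum_{i=1}^3\lambda_iu_i.\]
We can make these choices so that
\begin{equation}\label{choices}
a\leq1,\quad b\leq c+1,\quad\sum_i\lambda_i\EE_i\leq\epsilon_0A_X,\quad\lambda_3\EE_3<\lambda A_X,\quad\Xi|_Y\succeq(c-1)M.
\end{equation}

\item \emph{A model with irreducible special fiber.}
After a finite base change, semistable reduction gives a smooth model $\cW\to C$ to which the $\Mob(U_i^\circ)$ descend and whose special fiber $B$ is reduced with simple normal crossings. Let $\Delta\sim_\bQ\Xi$ be general. It is big over $C$, so a $(K_\cW+\Delta)$-MMP with scaling over $C$ terminates. This is also a $(K_\cW+B+\Delta)$-MMP. For $c$ large, Lemma~\ref{mmp} applies to the strict transform of $Y$. Its image $Z$ is not covered by $L$-negative curves, so the outcome is not a Mori fiber space. We obtain a $\bQ$-factorial model $\cZ\to C$ on which $L=K_\cZ+B_\cZ+\Xi_\cZ$ is semiample.

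Sections of $lL$ lie in $\cR^\circ_{l(1+a,b)}$, and for $l$ divisible they generate $lL|_Z$. By Step 2,
\begin{equation}\label{sandwich}
L|_Z\leq(1+a)K_X+bM.
\end{equation}
With Lemma~\ref{mmp} and \eqref{choices}, this gives, for every prime divisor $\Phi\subset Z$,
\begin{equation}\label{coeff}
A_X(\Phi)-1+\Diff(\Phi)+(\Xi_\cZ|_Z-\Xi|_Y)(\Phi)\leq\sum_i\lambda_i\EE_i(\Phi)\leq\epsilon_0A_X(\Phi).
\end{equation}
The last two terms on the left are non-negative. Since $A_X(\Phi)>0$, we get $\Diff(\Phi)<1$. So $Z$ meets no other component of the special fiber, and it is the whole fiber. By adjunction $Z$ is klt. We also get $A_X(\Phi)\leq1$ for every prime divisor $\Phi\subset Z$.

\item \emph{Claim.} If $c$ is large, the birational map $f:Z\dashrightarrow X$ is a morphism.

Let $X^+\to X$ be a $\bQ$-factorial model which extracts exactly the exceptional divisors with $A_X\leq1$ and dominates the fixed $\bQ$-factorialization. Every divisor of $Z$ appears on $X^+$. So the trace $L^+$ of $L|_Z$ on $X^+$ has the same section ring as $L|_Z$. Fix a resolution $\wh X$ of $X$ and an integer $c_0$ such that $K_{\wh X}+c_0M$ is big. By Lemma~\ref{mmp}, \eqref{choices} and \eqref{sandwich},
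\[(c-1-c_0)M\preceq L^+\preceq(1+a)K_X+(c+1)M.\]
Hence the class of $L^+-cM$ lies in a bounded subset of $N^1(X^+)$ which depends only on $(X,\sF)$.

Since $X$ is of klt type, $X^+$ is a Mori dream space over $X$ by \cite[Corollary 1.3.2]{BCHM}. So $N^1(X^+)$ is covered by finitely many rational polyhedral cones with the following property. For each cone there is a birational contraction of $X^+$ over $X$ which preserves the section rings of the divisors in the cone and makes them semiample over $X$. Each of the finitely many generators then becomes semiample after adding a multiple of $M$. Therefore, for $D$ in a bounded set and $c$ uniformly large, the transform of $D+(c-1)M$ is semiample. It follows that the ample model of $D+cM$ maps to $X$. Apply this to $D=L^+-cM$. Since $L|_Z$ is semiample, $Z$ maps to that ample model, and hence to $X$.

\item \emph{Claim.} On $\cZ$, we have $K_\cF|_Z=M$ at the generic point $\xi$ of every prime divisor $\Phi$ of $X$.

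The fiber $Z$ is normal, so $\cZ\to C$ is smooth at $\xi$. Let $H_i$ be the trace of $\Mob(U_i^\circ)$ on $\cZ$. The numbers $(H_i|_Z-\Mob\ol U_i)(\Phi)$ are non-negative integers. We have $A_X(\Phi)=1$ and $\EE_1(\Phi)=\EE_2(\Phi)=0$. By \eqref{coeff}, the sum of these integers with weights $\lambda_i$ is at most $\lambda_3\EE_3(\Phi)<\lambda$. So they vanish for $i=1,2$. That is, $H_i|_Z=D_{u_i}$ at $\xi$.

By Step 3, $U_1^\circ$ therefore generates $\cO(H_1)$ and defines a relative immersion near $\xi$. Its Jacobians generate $\cO((r+1)H_1+K_\cF)$ in codimension one there, so $H_2\geq(r+1)H_1+K_\cF$ near $\xi$. Restricting to $Z$ gives $M\geq K_\cF|_Z$ at $\xi$. The opposite inequality holds because a local generator of $\det T_\cF$ restricts to a regular $r$-vector tangent to $\sF$.

\item \emph{Deformation of $(X,\sF)$.}
Both $Z$ and $X$ have rational singularities, so $R^1f_*\cO_Z=0$. By \cite[Proposition 11.4]{KM92}, a contraction with this property extends to any deformation of its source. Thus, over a small disc around $0$, there is a proper morphism $\cZ\to\cX$ extending $f$, where $\cX$ is a flat proper analytic deformation of $X$. After shrinking the disc, $\cX$ is normal and Cohen--Macaulay, its fibers are normal, and $\cZ\to\cX$ is an isomorphism in codimension one on every fiber of $\cX$.

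\emph{Claim.} $K_\cF$ is $\bQ$-Cartier on $\cX$ near $X$.

Choose $m$ such that $mM$ is Cartier and $\cO_X(K_X+mM)$ is globally generated. We first lift the sections of this sheaf. Let $W$ be a resolution of the generic fiber of $\cZ$. By Step 1 and Proposition~\ref{generation}(1), $\vol(K_{\cF_W}+tK_W)\geq(1-\epsilon)^nv$ for arbitrarily small $t$ and $\epsilon$. So $K_{\cF_W}$ is big. Choose integers $d,l>0$ and a rational function $g$ with $\dv g+l(dK_{\cF_W}-K_W)\geq0$. After multiplying by a power of $\tau$, we may assume that $g$ has a nonzero reduction $\bar g$.

Let $U\subset\cR_{a',b'}$ lift a space given by Proposition~\ref{generation} for a small $\epsilon$, and put
\[\Pi=\mu\Big(\Mob(U^\circ)-\frac{a'}l\dv g\Big),\qquad\mu=\frac m{b'+a'd}.\]
On the generic fiber $\Pi\leq mK_{\cF_W}$. On $Y$,
\[\Pi|_Y\geq mM+\mu a'\Big(K_X-dM-\frac1l\dv\bar g\Big)-m\epsilon A_X.\]
Since $\mu a'<m\epsilon$, the right side is at least $mM-\frac12A_X$ for $\epsilon$ small. By $(*)$, every section of $K_X+mM$ is the reduction of a section of $K_W+mK_{\cF_W}$. These lifts are sections near $X$ of the reflexive sheaf $\cG=\cO_\cX(K_\cX+mK_\cF)$.

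The sheaf $\cG/\tau\cG$ is torsion-free on $X$. By Step 7 its reflexive hull is $\cO_X(K_X+mM)$. The lifted sections generate this hull, so $\cG/\tau\cG=\omega_X\otimes\cO_X(mM)$. Hence $\cG$ is a maximal Cohen--Macaulay sheaf. For such a sheaf, duality commutes with restriction to a Cartier divisor \cite[Proposition 3.3.3]{BH93}. So
\[\cO_\cX(-mK_\cF)|_X=\mathscr H\!om(\cG,\omega_\cX)|_X=\mathscr H\!om(\cG/\tau\cG,\omega_X)=\cO_X(-mM).\]
This is invertible, and Nakayama's lemma proves the claim.

\item \emph{Conclusion.}
By Step 8, for small $t$ the fiber $(\cX_t,\cF_t)$ is a normal projective model of $(\cY_t,\cF_t)$, and $K_{\cF_t}$ is ample of volume $v$. All but countably many $t\in C$ lie over the generic point of $T$ over $k_0$. Fix such a $t$, and an integer $m'$ such that $m'K_{\cF_t}$ is very ample.

Specializing, we get for $j\gg0$ a normal model $(X'_j,\sF'_j)$ of $(X_j,\sF_j)$ with $m'K_{\sF'_j}$ very ample and $K_{\sF'_j}^n=v$. Since $K_{\sF_j}\leq\KK_{\sF_j}$ and $K_{\sF_j}$ is nef, the negativity lemma gives $K_{\sF_j}\leq K_{\sF'_j}$. The volumes agree, so these b-divisors are equal by Lemma~\ref{volumes}(5). Each is ample on its own model, so $X_j\dashrightarrow X'_j$ is an isomorphism. Thus $j!K_{\sF_j}$ is very ample for $j\gg0$. This contradiction proves that $m(n,v,w)$ exists.

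With $m=m(n,v,w)$, every $X$ in $\cS_{n,v,w}$ embeds with degree $m^nv$ in a projective space of dimension less than $m^nv+n$. So the varieties $X$ and their tangent sheaves are bounded. The saturated subsheaves $T_\sF\subset T_X$ have the fixed degree $-m^{n-1}v$. By Grothendieck's lemma \cite[Lemma 1.7.9]{HuL10}, they are parametrized by a Quot scheme of finite type. Take the closure of the points that occur, and stratify it so that the universal subsheaf restricts to a foliation on each fiber. This gives the required family.\qedhere
\end{enumerate}
\end{proof}

\section{Applications}
We first deduce the analogues of the results of \cite{Che21} and \cite{Pas24}.

\begin{cor}\label{hilb}
The members of $\cS_{n,v,w}$ have finitely many Hilbert functions $\chi(mK_\sF)$. The index of $K_\sF$ and the embedding dimensions of $X$ are bounded on $\cS_{n,v,w}$. Conversely, the canonically polarized foliated $n$-folds with a given Hilbert function lie in a single $\cS_{n,v,w}$, so they are bounded.
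\end{cor}
\begin{proof}
The bounds on the index and the embedding dimension follow from Theorem~\ref{key}. With $m=m(n,v,w)$, the sheaves $\cO_X(iK_\sF)$ for $0\leq i<m$ are bounded. So they have finitely many Hilbert polynomials with respect to $mK_\sF$. For the converse, Riemann--Roch on a normal variety gives, for divisible $l$,
\[\chi(lK_\sF)=\frac{K_\sF^n}{n!}\,l^n-\frac{K_\sF^{n-1}\cdot K_X}{2(n-1)!}\,l^{n-1}+O(l^{n-2}).\qedhere\]
\end{proof}

\begin{thm}\label{dcc}
Fix $n$ and $\lambda>0$. The volumes of the minimal foliated $n$-folds with $K_\sF^{n-1}\cdot K_X\leq\lambda K_\sF^n$ satisfy the descending chain condition.
\end{thm}
\begin{proof}
Proposition~\ref{effective}(1) and Lemma~\ref{volumes}(1) give $K_\sF^n\geq(m_0(\lambda+1))^{-n}$. So a strictly decreasing sequence of volumes has a limit $v>0$, and Proposition~\ref{family} applies. Fix a member $(X,\sF)$ of the resulting subsequence. Step 1 of the proof of Theorem~\ref{key} uses only that $(X,\sF)$ is minimal. Combining \eqref{upper} with Proposition~\ref{generation}(1) and letting $\epsilon\to0$ gives $K_\sF^n\leq v$. This is a contradiction.
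\end{proof}

\begin{rmk}\label{sharp}
Both numerical hypotheses in Theorem~\ref{main} are needed.
\begin{enumerate}
\item There are unbounded sets of smooth canonically polarized foliated surfaces of fixed volume \cite[Example 4.1]{Pas24}. So $w$ cannot be omitted.
\item Fix $d\geq4$, and let $p>q>1$ be coprime. Take a very general foliation of degree $d$ on $\bP^2$ with linear part $px\partial_x+qy\partial_y$ at the origin. It is linearizable there, and its other singularities are reduced. On the blow-up with weights $(p,q)$ it has canonical singularities, and $K_\sF=(d-1)H-E$ is ample. Here $H$ is the pullback of a line and $E$ is the exceptional curve. We have
\[K_\sF^2=(d-1)^2-\frac1{pq},\qquad K_\sF\cdot K_X<0,\qquad K_\sF\cdot E=\frac1{pq}.\]
So the index is unbounded, although the volumes lie in a compact subset of $\bR_{>0}$.
\end{enumerate}
\end{rmk}

\begin{rmk}\label{cusps}
For surfaces, cusps cause no additional difficulty. Minimal partial du Val resolutions are minimal in our sense. Take a sequence of them with $K_\sF^2=v$ and $K_\sF\cdot K_X\leq w$, and apply Proposition~\ref{family}. By Seidenberg's theorem, the geometric generic fiber has a smooth model with reduced singularities. On it $\vol(K_\cF)\leq v$ by Lemma~\ref{generic}, and $\vol(K_\cF)\geq v$ by Step 1 above and Proposition~\ref{generation}(1). The Zariski decomposition specializes, and for $j\gg0$ its positive part $P_j$ satisfies $K_{\sF_j}\leq P_j$. By Lemma~\ref{volumes}(5) the two are equal. So a fixed multiple of $K_{\sF_j}$ is integral on a resolution, and it is Cartier because $X_j$ has rational singularities. Thus the index is bounded. By Proposition~\ref{effective}(1), $K_\sF\cdot K_X$ is also bounded below, so it takes finitely many values. Boundedness now follows from \cite[Corollary 3.3]{Pas24}.
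\end{rmk}

\end{document}
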